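\documentclass{article}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\Esp}{E_{\mathrm{sp}}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{The reliability function with feedback:\\ a controlled martingale approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
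\maketitle

\begin{abstract}
We study codes of fixed length for memoryless channels with noiseless feedback, treating the receiver's posterior as a measure-valued martingale which the encoder controls. For every discrete memoryless channel with positive transition probabilities, and at every positive rate, we prove that the optimal error exponent exists and identify it as the limit of the values of explicit finite-dimensional deterministic games. The $k$-th value is within $O(k^{-1/8})$ of the limit. The reliability function is therefore computable, and it is approached by codes which consult the feedback a bounded number of times.

A verification theorem for the same control problem gives answers in closed form. In particular, on the Gaussian channel with an energy constraint imposed for every realisation of the noise, feedback achieves Shannon's sphere-packing exponent at all rates below capacity.
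\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

Noiseless feedback does not increase the capacity of a memoryless channel \citep{shannon56}, but it can make a code of given length much more reliable. Let $p(n,M)$ be the least error probability with which one of $M$ equally likely messages can be sent in exactly $n$ channel uses, when the transmitter sees all past outputs, and put
\[
E_n(R)=-\frac1n\log p\big(n,\lceil e^{nR}\rceil\big).
\]
The problem of finding the limit of $E_n(R)$, the \emph{reliability function with feedback}, goes back to \citet{dobrushin62} and \citet{berlekamp64}. We treat it here as the problem of controlling a probability measure, namely the receiver's posterior on the messages. This leads to a characterisation of the limit for all discrete channels with positive transition probabilities, and to a closed formula for the Gaussian channel.

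For discrete channels the answer is known at high rates. The sphere-packing exponent remains an upper bound in the presence of feedback. This was shown by \citet{dobrushin62} under symmetry assumptions, and in general by \citet{nakiboglu19}, who completed an argument sketched by \citet{augustin78}. Above the critical rate it meets the random coding bound \citep{gallager65}. At lower rates feedback can help. \citet{berlekamp64} found the zero-rate exponent of the binary symmetric channel, among others. \citet{zigangirov70} showed that on this channel the sphere-packing exponent is attained on an interval reaching below the critical rate. His scheme was extended to general channels by \citet{dyachkov75}, and his bound was improved at low rates by \citet{burnashev88}. These bounds leave a gap. For a general channel we know of no earlier proof that $E_n(R)$ converges at low rates, and of no method of approximating its upper or lower limit to a prescribed accuracy. Codes of random length pose a different problem, which was solved by \citet{burnashev76}.

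A second classical setting is the channel with additive Gaussian noise. If only the expected energy is constrained, the error probability decays faster than exponentially \citep{schalkwijk66}. If the constraint must hold for every realisation of the noise, the sphere-packing exponent of \citet{shannon59} is again an upper bound, and it is attained at rate zero. Both observations go back to \citet{pinsker68}; see also \citet{burnashev14}. Shannon's codes attain the bound above the critical rate. We know of no result which attains it at all the rates in between.

Our main result, Theorem~\ref{T_main}, states that on every discrete channel with positive transition probabilities $E_n(R)$ has a limit $E(R)$, and that for all large $k$,
\[
G_k(R)\le E(R)\le G_k(R)+Ck^{-1/8}.
\]
Here $G_k(R)$ is given by an explicit Bellman recursion with $k$ steps and $O(k^3)$ real variables, in which neither the block length nor the message set appears. No symmetry is assumed. We also prove a verification theorem. It shows that the Gaussian reliability function equals the sphere-packing exponent at every rate (Theorem~\ref{T_gauss}), and it yields the zero-rate exponent of a class of channels which includes the asymmetric binary ones (Theorem~\ref{T_zero}). The general result has two limitations. It describes $E(R)$ as a limit with an error bound, and not by a single-letter expression. It also leaves out channels with zero transition probabilities.

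The point of view is taken from \citet{cox24}. They develop stochastic control for measure-valued martingales steered by function-valued controls, and note that such a process can be read as the filter of a constant signal under controlled observation. A message is such a signal, and a feedback code is such a control. Their theorems concern discounted problems in continuous time and are not applied here. We do follow their plan of reducing the measure-valued state to finitely many coordinates, comparing two states through a penalty, and solving examples by verification. Their reduction rests on the fact that supports cannot grow. In our problem the support is exponentially large, and the main task is to find a reduction which is uniform in its size.

Several other ingredients have earlier sources. Powers of the posterior drive the schemes of \citet{zigangirov70} and \citet{dyachkov75}, and choosing the power afresh on successive sub-blocks is an idea of \citet{augustin78}. That a random code has only a short list of exceptional words is familiar from list decoding \citep{elias57}. Our comparison argument combines the guide process of \citet{krasovskii88} with approachability \citep{blackwell56}, implemented by exponential weights \citep{cesa06}. For adaptive experiments on a fixed number of arms, a related reduction to batches appears in \citet{komiyama22}. The potential in our verification theorem is a Moreau envelope, and it caps weights in a way reminiscent of \citet{warmuth08}.

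We proceed as follows. Sections~\ref{S_mvm} and~\ref{S_control} set up the posterior martingale and the control problem. Section~\ref{S_main} introduces the reduced Bellman equation and states the main result, whose two halves are proved in Sections~\ref{S_ach} and~\ref{S_comp}. Section~\ref{S_ver} contains the verification theorem and Section~\ref{S_app} its applications. An approximation lemma is left to Appendix~\ref{S_round}.

\medskip
\noindent\textbf{Notation.} Logarithms are natural, and $[M]=\{1,\dots,M\}$.
\begin{itemize}
\item $\Pc(\Xc)$ is the set of probability measures on $\Xc$. We write $Q(\varphi)$ for the integral of $\varphi$ against $Q$, and $H(Q)$ for the Shannon entropy.
\item Except in Sections~\ref{S_ver} and~\ref{S_gauss} and the appendix, the channel $W(y|x)$ has finite alphabets $\Xc,\Yc$ and positive entries. We fix $B\ge1$ with $W\ge e^{-B}$. In particular $\log|\Yc|\le B$.
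\item For $s>0$ and $P\in\Pc(\Xc)$ we set $f_{s,P}(y)=P\big(W(y|\cdot)^s\big)^{1/s}$. For a finite channel this lies in $[e^{-B},1]$.
\item In Sections~\ref{S_main}--\ref{S_comp}, the constants $C$ and $k_0$ depend only on $W$ and $R$, and are bounded for $R$ in compact subsets of $(0,\infty)$. They may increase from line to line.
\end{itemize}

\section{Posterior martingales}\label{S_mvm}

\begin{definition}
An \emph{$(n,M)$-code} assigns a function $\chi_h\colon[M]\to\Xc$ to each \emph{history} $h\in\Yc^t$, $0\le t<n$. The message $\Theta$ is uniform on $[M]$, and after the outputs $h$ the next input is $\chi_h(\Theta)$. The \emph{likelihoods} are defined by
\[
w_\emptyset(m)=1,\qquad w_{hy}(m)=w_h(m)\,W(y|\chi_h(m)).
\]
\end{definition}

The posterior $\xi_t$ of $\Theta$ given $h=(Y_1,\dots,Y_t)$ is proportional to $w_h$. By Bayes' rule,
\begin{equation}\label{eq_mvm}
\xi_{t+1}(\varphi)=\xi_t(\varphi)+\frac{\Cov_{\xi_t}\big(\varphi,\,W(Y_{t+1}|\chi_h)\big)}{\xi_t\big(W(Y_{t+1}|\chi_h)\big)},\qquad\varphi\colon[M]\to\R.
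\end{equation}
Thus $\xi$ is a measure-valued martingale controlled by the function $\chi_h$, and \eqref{eq_mvm} is a discrete-time form of the state equation of \citet{cox24}. We shall observe the state through the quantities
\[
Z_s(S,h)=\Big(\sum_{m\in S}w_h(m)^s\Big)^{1/s},\qquad s>0,\quad\emptyset\ne S\subseteq[M].
\]
However large $S$ is, the control acts on $Z_s(S,h)$ only through one element of $\Pc(\Xc)$.

\begin{lemma}\label{L_tilt}
Let $P$ be the image under $\chi_h$ of the probability measure on $S$ proportional to $w_h^s$. Then $Z_s(S,hy)=Z_s(S,h)f_{s,P}(y)$ for every $y$.
\end{lemma}

\begin{proof}
Group the terms of $Z_s(S,hy)^s$ according to the value of $\chi_h(m)$.
\end{proof}

\section{Control problem and dynamic programming}\label{S_control}

The best decoder picks a most likely message. For a given code, define
\[
\err(w)=\min_{j\in[M]}\sum_{m\ne j}w(m),\qquad V(h)=\sum_{h'\in\Yc^{n-|h|}}\err(w_{hh'}).
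\]
The error probability is $V(\emptyset)/M$, and $V(h)=\sum_yV(hy)$ when $|h|<n$. For $M\ge2$ we have $e^{-nB}\le V(h)\le V(\emptyset)\le M$. Backward induction gives $p(n,M)=v_n(1)/M$, where
\begin{equation}\label{eq_bellman}
v_0=\err,\qquad v_{t+1}(w)=\min_{\chi\colon[M]\to\Xc}\ \sum_yv_t\big(w\,W(y|\chi)\big).
\end{equation}
Note that $p(n,M)$ is non-increasing in $n$, since outputs can be ignored. It is non-decreasing in $M$, since the message with the largest conditional error probability can be discarded.

The dimension of \eqref{eq_bellman} grows exponentially with $n$. The following Hamiltonian describes one step in terms of finitely many variables.

\begin{definition}\label{D_ham}
Let $I$ be a finite set, whose elements are divided into \emph{clouds} and \emph{atoms}. Each cloud $i$ has an \emph{order} $s_i>0$, and we put $s_i=1$ for atoms. An \emph{action} gives a distribution $P_i\in\Pc(\Xc)$ to each cloud and a letter $x_i\in\Xc$ to each atom. Write $f_i=f_{s_i,P_i}$ for clouds and $f_i=W(\cdot|x_i)$ for atoms. For $\pi\in\Pc(I)$, set
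\[
\Hc(\pi)=\min_{\text{actions}}\ \log\sum_y\prod_{i\in I}f_i(y)^{\pi_i}.
\]
\end{definition}

\begin{lemma}\label{L_guide}
Fix a code with $M\ge2$ and non-empty sets $S_i\subseteq[M]$, $i\in I$, where $S_i$ is a singleton if $i$ is an atom. The sets need not be disjoint. Put $\Pi(h)=\prod_iZ_{s_i}(S_i,h)^{\pi_i}$. Then
\begin{equation}\label{eq_sub}
\sum_y\Pi(hy)\ge e^{\Hc(\pi)}\,\Pi(h),\qquad|h|<n.
\end{equation}
Moreover, if $|h|+N\le n$, there is $h'\in\Yc^N$ such that
\begin{equation}\label{eq_guide}
\frac{V(hh')}{V(h)}\le e^{-N\Hc(\pi)}\,\frac{\Pi(hh')}{\Pi(h)}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{L_tilt}, $\Pi(hy)/\Pi(h)=\prod_if_i(y)^{\pi_i}$ for some action. This gives \eqref{eq_sub}. Now sum each side of \eqref{eq_guide} over $h'$. The left side sums to one, and the right side to at least one by \eqref{eq_sub}. Hence \eqref{eq_guide} holds for some $h'$.
\end{proof}

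\section{The reduced Bellman equation}\label{S_main}

For $P\in\Pc(\Xc)$, $Q\in\Pc(\Yc)$ and $\delta\ge0$, let
\begin{equation}\label{eq_psi}
\psi(P,Q,\delta)=\inf_{s>0}\Big\{\frac\delta s+Q(\log f_{s,P})\Big\}.
\end{equation}
This takes values in $[-B,0]$, and is concave and non-decreasing in $\delta$.

The reduced state has two parts. Most messages lie in \emph{tiers} $0,\dots,J$, where tier $j$ stands for about $e^{njR/J}$ messages of log-likelihood at most $n\lambda_j$. A bounded number of exceptional messages are followed individually, in \emph{slots} with levels $a_i$.

\begin{definition}\label{D_game}
Let $R>0$, $k\ge2$ and $J=k^2$. The game $\Gc_k(R)$ has $k$ rounds. Its state after $t$ rounds is a pair $\lambda=(\lambda_0,\dots,\lambda_J)\in\R^{J+1}$, $a\in\R^{tJ}$, and initially $\lambda=0$. In each round the \emph{encoder} chooses $P_j\in\Pc(\Xc)$ for each tier and $x_i\in\Xc$ for each slot. \emph{Nature} then chooses $Q\in\Pc(\Yc)$, and the state becomes
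\begin{align}
\lambda_i'&=\max_{i\le j\le J}\Big\{\lambda_j+\frac1k\,\psi\Big(P_j,Q,\frac{(j-i+1)R}{k}\Big)\Big\},\label{eq_tier}\\
a_i'&=a_i+\frac1k\,Q\big(\log W(\cdot|x_i)\big),\label{eq_slot}
\end{align}
with $J$ new slots of level $\lambda_0$ appended to $a'$. Let $a_{(2)}$ be the second largest coordinate of $a$, counted with multiplicity, and put
\[
\Phi(\lambda,a)=\max\Big\{a_{(2)},\ \max_j\big(\lambda_j+jR/J\big)\Big\}.
\]
If Nature plays $Q_1,\dots,Q_k$ and the final state is $(\lambda,a)$, the encoder receives
\[
R-\frac1k\sum_{t=1}^kH(Q_t)-\Phi(\lambda,a).
\]
\end{definition}

The value of the game is $G_k(R)=u_0(0,\emptyset)$, where
\begin{equation}\label{eq_reduced}
u_k=R-\Phi,\qquad u_t(\lambda,a)=\sup_{(P_j),(x_i)}\ \inf_Q\Big\{u_{t+1}(\lambda',a')-\frac1kH(Q)\Big\}.
\end{equation}
We record three facts, all immediate by induction. Every coordinate of the state stays in $[-B,0]$. We always have $\lambda_0\ge\dots\ge\lambda_J$. Finally, $\lambda_0$ and the level of each slot are non-increasing in time.

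Our main result says that \eqref{eq_reduced} captures the exponential behaviour of \eqref{eq_bellman}.

\begin{theorem}\label{T_main}
Let $W$ be a discrete memoryless channel with positive transition probabilities, and let $R>0$. Then $E(R)=\lim_nE_n(R)$ exists, and
\begin{equation}\label{eq_main}
G_k(R)\le E(R)\le G_k(R)+Ck^{-1/8},\qquad k\ge k_0.
\end{equation}
Furthermore $|E_n(R)-E(R)|\le Cn^{-1/32}$ for $n\ge k_0^4$, and for $k\ge k_0$ the exponent $G_k(R)$ is achieved by codes which consult the feedback only $k-1$ times.
\end{theorem}

We need one property of the game before assembling the proof.

\begin{lemma}\label{L_scale}
We have $|G_k(R)|\le R+B$, and $G_k(\kappa R)\ge G_k(R)-(\kappa-1)B$ for $\kappa\ge1$.
\end{lemma}

\begin{proof}
Every payoff lies in $[-B,R+B]$. By concavity, $\psi(P,Q,\kappa\delta)\le\psi(P,Q,\delta)+(\kappa-1)B$. So if the same moves are made in $\Gc_k(\kappa R)$ and in $\Gc_k(R)$, each final coordinate in the first game exceeds its counterpart in the second by at most $(\kappa-1)B$. For a fixed state, $R-\Phi$ is non-decreasing in $R$. The claim follows.
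\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_main}]
Let $k\ge k_0$ and $n\ge k^4$. If $k$ divides $n$, Theorems~\ref{T_ach} and~\ref{T_comp} below give
\begin{equation}\label{eq_sandwich}
G_k(R)-\frac{Ck\log n}{n}\le E_n(R)\le G_k(R)+Ck^{-1/8}.
\end{equation}
Otherwise let $n_-<n<n_+$ be the adjacent multiples of $k$. Monotonicity of $p$ in $n$ gives
\[
n_-E_{n_-}(nR/n_-)\le nE_n(R)\le n_+E_{n_+}(nR/n_+),
\]
so by Lemma~\ref{L_scale}, \eqref{eq_sandwich} still holds with a larger $C$. Letting $n\to\infty$ and then $k\to\infty$ shows that the limit exists and satisfies \eqref{eq_main}. The choice $k=\lfloor n^{1/4}\rfloor$ gives the rate of convergence. The last claim is part of Theorem~\ref{T_ach}.
\end{proof}

\begin{remark}
The constants $C$ and $k_0$ can be read off from the proofs, and $p(n,M)$ is a minimum over finitely many codes. There is therefore an algorithm which, given rational $W$, $R$ and $\varepsilon$, computes $E(R)$ to within $\varepsilon$. We make no claim of efficiency. Lemma~\ref{L_scale} and monotonicity of $p$ in $M$ also show that $E$ is locally Lipschitz on $(0,\infty)$.
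\end{remark}

\section{Achievability}\label{S_ach}

\begin{theorem}\label{T_ach}
Let $k\ge k_0$ and $n=kN\ge k^4$. There is an $(n,\lceil e^{nR}\rceil)$-code which consults the feedback only at times $N,2N,\dots,(k-1)N$ and has error probability at most $n^{Ck}e^{-nG_k(R)}$.
\end{theorem}

\begin{proof}
Fix a strategy which guarantees $G_k(R)-1/n$ to the encoder, and put $\gamma=nR/J=NR/k$. We cut the transmission into $k$ blocks of length $N$, and take as Nature's $t$-th move the empirical distribution $Q_t$ of the $t$-th output block. Each message is kept in a tier or in a slot, with at most one message per slot. We arrange that after $t$ blocks, whatever the history $h$,
\begin{enumerate}
\item[(a)] tier $j$ holds at most $2n^te^{j\gamma}$ messages, each with $\log w_h(m)\le n\lambda_j$;
\item[(b)] a message in slot $i$ has $\log w_h(m)\le na_i$.
\end{enumerate}
For $t=0$ we put every message in tier $J$. Suppose (a) and (b) hold for some $t<k$, and let $(P_j),(x_i)$ be the move prescribed by the strategy.

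\underline{Step~1.} In the next block a message in slot $i$ repeats the letter $x_i$. By \eqref{eq_slot}, this preserves (b). Each message in tier $j$ is given a random word $X\in\Xc^N$ with law $P_j^{\otimes N}$, independently of the others.

Fix an output block $y\in\Yc^N$ with empirical distribution $Q$, and let $T=\sum_{l\le N}\log W(y_l|X_l)$. The mean of $e^{sT}$ is $\exp(sNQ(\log f_{s,P_j}))$. Markov's inequality, applied along a minimising sequence in \eqref{eq_psi}, gives
\[
\P\big(T>N\psi(P_j,Q,\delta)\big)\le e^{-N\delta}.
\]
Define the \emph{drop} of the message as the least integer $d\ge0$ with $T\le N\psi(P_j,Q,(d+1)R/k)$, or $\infty$ if there is none. The drop is at least $d$ with probability at most $e^{-d\gamma}$.

A message with drop $d\le j$ moves to tier $j-d$. By \eqref{eq_tier}, its new log-likelihood is at most $n\lambda'_{j-d}$. A message with a larger drop is \emph{exceptional} and is put in a new slot. Its log-likelihood is at most $n\lambda_j\le n\lambda_0$, as (b) requires.

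\underline{Step~2.} We must check that the tiers stay small and that there are enough new slots. If $Z$ is a sum of independent indicators with mean at most $z$, then
\[
\P(Z\ge l)\le z^l/l!\le(ez/l)^l,\qquad l=1,2,\dots
\]
The mean number of messages moving to tier $i$ is at most $2(J+1)n^te^{i\gamma}$. Since $n\ge e^2(J+1)$, this number exceeds $2n^{t+1}e^{i\gamma}$ with probability at most $e^{-n}$. The mean number of exceptional messages is at most
\[
2(J+1)n^te^{-\gamma}\le n^ke^{-\gamma}\le e^{-\gamma/2},
\]
because $n/\log n\ge2k^3/R$ when $n\ge k^4$ and $k\ge k_0$. So there are $J$ or more of them with probability at most $e^{-J\gamma/2}=e^{-nR/2}$. There are at most $e^{nB/k}$ output blocks, and
\[
e^{nB/k}\big((J+1)e^{-n}+e^{-nR/2}\big)<1.
\]
Some choice of words therefore works for every output block. We fix such a choice for each history $h$, which completes the induction.

\underline{Step~3.} After the last block, bound $\err(w_h)$ by leaving out the message, if any, in the highest slot. By (a) and (b),
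\[
\err(w_h)\le\big(k^3+2(J+1)n^k\big)e^{n\Phi(\lambda,a)}.
\]
The final state depends on $h$ only through $(Q_1,\dots,Q_k)$. There are at most $(N+1)^{k|\Yc|}$ such sequences, and each arises from at most $\exp(N\sum_tH(Q_t))$ histories. The strategy ensures that
\[
N\sum_tH(Q_t)+n\Phi(\lambda,a)\le n\big(R-G_k(R)\big)+1.
\]
Summing over $h$ and dividing by $M\ge e^{nR}$ gives the result.
\end{proof}

\section{Comparison with an arbitrary code}\label{S_comp}

\begin{theorem}\label{T_comp}
Let $k\ge k_0$ and $n=kN\ge k^4$. Then $E_n(R)\le G_k(R)+Ck^{-1/8}$.
\end{theorem}

The proof turns an optimal code into a strategy for the encoder. The strategy runs the code on a fictitious output sequence, and attaches to each tier a set of messages, its \emph{shadow}. A shadow should be nearly as likely as its tier, and at least as large. We combine the two shortfalls in a single penalty, whose slope determines the order $s$ at which the shadow is observed.

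\begin{proof}
Fix an optimal $(n,M)$-code with $M=\lceil e^{nR}\rceil$, and set
\begin{gather*}
\eta=k^{-1/8},\qquad q=\lceil\eta^{-3}\rceil,\qquad\tau=q/k\in[\eta^5,2\eta^5],\\
D=\sqrt{4B+2R+4},\qquad R'=R-2D\eta,\qquad r_j=jR'/J.
\end{gather*}
We may assume $R'\ge R/2$. We shall play $\Gc_k(R')$, with the rounds grouped into \emph{epochs} of $q$ rounds each. The last epoch may be shorter, and there are at most $2\eta^{-5}$ epochs.

\underline{Step~1: the invariant.} After $t$ rounds the strategy holds a history $h$ of length $tN$. Put
\[
b=\frac1k\sum_{u\le t}H(Q_u)+\frac1n\log\frac{V(h)}{V(\emptyset)}.
\]
Then $b\ge-(B+R+1)$, and $b$ increases by at most $B/k$ in each round.

Between epochs, each tier $j$ has a shadow $S_j\subseteq[M]$, a non-empty set on which $w_h$ is constant. Write this constant as $e^{n\ell_j}$, and let $|S_j|=e^{n\sigma_j}$. The two shortfalls and the penalty are
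\[
d_j=\lambda_j+b-\ell_j,\qquad z_j=r_j+2D\eta-\sigma_j,\qquad\Gamma(z)=\eta z+\frac{\max(z,0)^2}{2\eta^2}.
\]
Each slot $i$ has a single message $m_i$ as its shadow, and different slots have different shadows. We claim that, for a constant $C_1$ depending only on $W$ and $R$, the encoder can ensure that after $l$ epochs
\begin{align}
d_j+\Gamma(z_j)&\le lC_1\eta^6&&\text{for every tier }j,\label{eq_inv1}\\
a_i+b-\tfrac1n\log w_h(m_i)&\le lC_1\eta^6+(R+1+4B)\eta&&\text{for every slot }i.\label{eq_inv2}
\end{align}
For $l=0$ take $S_j=[M]$. Then $d_j=0$ and $z_j\le0$, and there are no slots.

We first draw some consequences of \eqref{eq_inv1}. Its right side is at most $2C_1\eta$, which is at most $1$ for $k\ge k_0$. We always have $d_j\ge-(2B+R+1)$ and $z_j\ge-(R+1)$. Hence
\begin{equation}\label{eq_conseq}
z_j\le D\eta,\qquad d_j\le lC_1\eta^6+(R+1)\eta,\qquad|S_j|\ge e^{n(r_j+D\eta)}\ge k^3e^{nr_j}.
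\end{equation}

\underline{Step~2: play during an epoch.} Assume \eqref{eq_inv1} and \eqref{eq_inv2} at the start of an epoch. Let $I$ consist of the tiers, regarded as clouds, and of the slots existing at that moment, regarded as atoms. Cloud $j$ carries the set $S_j$ and the order $s_j$ defined by
\[
1/s_j=\Gamma'(z_j)\in[\eta,\ \eta+D/\eta].
\]
An atom carries the singleton containing its shadow. These sets and orders stay fixed during the epoch. For $\iota\in I$, let $\Lambda_\iota=\frac1n\log Z_{s_\iota}(S,h)$, where $S$ is the set carried by $\iota$ and $h$ is the current history.

Each tier has an \emph{ancestor} among the clouds. At the start of the epoch it is its own ancestor. After a round, tier $i$ inherits the ancestor of an index $j$ attaining the maximum in \eqref{eq_tier}. We also keep scores $g_\iota$, $\iota\in I$, which start the epoch at zero.

A round is played as follows. Let $\pi\in\Pc(I)$ be proportional to $\exp(k\eta g_\iota)$, and take an action attaining $\Hc(\pi)$, with associated functions $f_\iota$. The encoder gives each tier the distribution which this action assigns to its ancestor. Each slot in $I$ gets the letter assigned to it, and slots created during the epoch get arbitrary letters. The history is extended by a block $h'$ satisfying \eqref{eq_guide}. After Nature has played $Q$, the scores are changed by
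\[
\Delta g_\iota=\frac1kQ(\log f_\iota)+\Delta b-\Delta\Lambda_\iota,
\]
where $\Delta$ denotes the increment over the round.

By \eqref{eq_guide} and the Gibbs inequality $H(Q)+Q(\log f)\le\log\sum_yf(y)$,
\[
\sum_\iota\pi_\iota\Delta g_\iota\le\frac1k\Big(H(Q)+Q\Big(\log\prod_\iota f_\iota^{\pi_\iota}\Big)-\Hc(\pi)\Big)\le0.
\]
Both $\frac1kQ(\log f_\iota)$ and $\Delta\Lambda_\iota$ lie in $[-B/k,0]$, so the numbers $\Delta g_\iota$ lie in an interval of length $2B/k$. By Hoeffding's lemma, $\log\sum_\iota\exp(k\eta g_\iota)$ grows by at most $B^2\eta^2/2$ per round. Since $k\eta=\eta^{-7}$ and $|I|\le2k^3$, the scores at the end of the epoch satisfy
\begin{equation}\label{eq_score}
g_\iota\le\eta^7\big(\log(2k^3)+qB^2\eta^2/2\big)\le C\eta^6,\qquad\iota\in I.
\end{equation}

\underline{Step~3: new shadows.} We mark values at the end of the epoch by a star. Unstarred values refer to its start, except that $g_\iota$ is the final score. Consider a tier $i$ with ancestor $j$, and write $s=s_j$. Follow the chain of maximisers in \eqref{eq_tier} which leads from $j$ to $i$, and use the order $s$ in \eqref{eq_psi} at each link. This gives $i\le j$, $\lambda_i^*\le\lambda_j$, and
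\begin{equation}\label{eq_chain}
\lambda_i^*-\lambda_j+\frac{r_i-r_j}{s}\le\sum_{\text{rounds}}\frac1kQ(\log f_j)+\frac{qR}{Js}.
\end{equation}
The function $w_{h^*}$ takes at most $e^{n\varepsilon}$ values, where $\varepsilon=|\Xc||\Yc|\log(n+1)/n\le C\eta^{24}$. As the new shadow $S_i^*$ we take a level set of $w_{h^*}$ within $S_j$ which contributes most to $Z_s(S_j,h^*)^s$. Since $\Lambda_j=\ell_j+\sigma_j/s$,
\begin{equation}\label{eq_level}
\ell_i^*-\ell_j+\frac{\sigma_i^*-\sigma_j}{s}\ge\Lambda_j^*-\Lambda_j-\frac\varepsilon s.
\end{equation}
Combining \eqref{eq_score}, \eqref{eq_chain} and \eqref{eq_level}, and using $1/s\le C/\eta$, we obtain
\begin{equation}\label{eq_linear}
d_i^*-d_j+\frac{z_i^*-z_j}{s}\le g_j+\frac{qR}{Js}+\frac\varepsilon s\le C\eta^6.
\end{equation}

We also need upper bounds on the two increments separately. We have $-B\tau\le\ell_i^*-\ell_j\le0$ and $b^*-b\le B\tau$. Moreover, the right side of \eqref{eq_level} is at least $-2B\tau$ for $k\ge k_0$. Therefore
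\[
d_i^*-d_j\le2B\tau,\qquad z_i^*-z_j\le\sigma_j-\sigma_i^*\le2sB\tau.
\]
Let $\zeta=\max\{z_i^*-z_j,\,-2sB\tau\}$. Then $|\zeta|\le2sB\tau\le4B\eta^4$. Also $d_i^*-d_j+\zeta/s\le C\eta^6$: this is \eqref{eq_linear} if $\zeta=z_i^*-z_j$, and otherwise the left side is non-positive. The function $\Gamma$ is increasing, its derivative is $\eta^{-2}$-Lipschitz, and $\Gamma'(z_j)=1/s$. Hence
\[
d_i^*+\Gamma(z_i^*)-d_j-\Gamma(z_j)\le d_i^*-d_j+\frac\zeta s+\frac{\zeta^2}{2\eta^2}\le C\eta^6.
\]
Neither this constant nor the one in \eqref{eq_score} depends on $C_1$, and we take $C_1$ to be the larger of the two. Then \eqref{eq_inv1} holds after $l+1$ epochs.

A slot in $I$ keeps its shadow. The left side of \eqref{eq_inv2} has then changed by exactly its score, which is at most $C_1\eta^6$. A slot created during the epoch has final level at most $\lambda_0$. We give it a shadow in the old set $S_0$ which no other slot uses. This is possible by \eqref{eq_conseq}, as there are only $k^3$ slots in all. For such a slot the left side of \eqref{eq_inv2} is at most $d_0+2B\tau$. By \eqref{eq_conseq}, \eqref{eq_inv2} also holds after $l+1$ epochs.

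\underline{Step~4: the payoff.} At the end of the game $|h|=n$, so $V(h)=\err(w_h)$. For each tier, \eqref{eq_conseq} gives
\[
\err(w_h)\ge(|S_j|-1)e^{n\ell_j}\ge e^{n(\ell_j+r_j)}.
\]
Also, $\err(w_h)$ is at least the smaller of the likelihoods of any two distinct messages, and we apply this to the shadows of the two highest slots. With \eqref{eq_inv2} and \eqref{eq_conseq}, these bounds yield
\[
\Phi(\lambda,a)+b\le\frac1n\log V(h)+C\eta.
\]
By the definition of $b$,
\[
\Phi(\lambda,a)+\frac1k\sum_tH(Q_t)\le\frac1n\log V(\emptyset)+C\eta=\frac1n\log M-E_n(R)+C\eta.
\]
This holds whatever Nature plays, so $G_k(R')\ge E_n(R)-C\eta$. Finally, $G_k(R)\ge G_k(R')-C\eta$ by Lemma~\ref{L_scale}.
\end{proof}

\section{A verification theorem}\label{S_ver}

We now construct explicit supersolutions of \eqref{eq_bellman}. To cover Gaussian noise we allow more general channels. Let $\Xc$ be a compact metric space, and let $W(y|x)>0$ be densities with respect to a $\sigma$-finite measure $\mathrm{d}y$ which are continuous in $x$. Codes are required to be measurable, and sums over outputs become integrals. Put $\overline W(y)=\max_xW(y|x)$ and $\omega(y)=\log\big(\overline W(y)/\min_xW(y|x)\big)$, and assume that
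\begin{equation}\label{eq_integrable}
\int\overline We^{\varepsilon_0\omega^2}\dy<\infty\quad\text{for some }\varepsilon_0>0.
\end{equation}
Only one cloud will be needed. For a finite, possibly empty, family $\pi$ of positive weights with $c=1-\sum_i\pi_i\ge0$, write
\[
\Hc_s(\pi)=\inf_{(x_i),\,P}\ \log\int f_{s,P}(y)^c\prod_iW(y|x_i)^{\pi_i}\dy.
\]

\begin{theorem}\label{T_ver}
Let $\rho\ge0$, $s=1/(1+\rho)$, $\theta\in(0,\frac12]$ and $F\in\R$. Suppose that $\Hc_s(\pi)\le-F$ whenever all the weights $\pi_i$ are at most $\theta$, and also whenever one of them equals $\theta$. Then for each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that
\[
p(n,M)\le C_\varepsilon M^\rho e^{-n(F-\varepsilon)}\qquad\text{for all $n$ and $M$.}
\]
\end{theorem}

\begin{proof}
Let $M\ge2$, $\eta\in(0,\theta)$ and $K=\eta^{-2}$. For $L\in\R^M$ put $\Lambda(L)=\frac1s\log\sum_me^{sL_m}$ and
\[
\Psi(L)=\min\Big\{\theta z+\frac{|v|^2}{2K}+\Lambda(L-z\mathbf e_j-v)\colon j\in[M],\ z\ge0,\ v\in\R^M\Big\},
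\]
where $\mathbf e_j$ is the $j$-th unit vector and $|v|$ is the Euclidean norm. Since $s\le1$, the expression in braces is at least
\[
\theta z+\frac{|v|^2}{2K}-|v|+\log\sum_{m\ne j}e^{L_m}.
\]
So the minimum is attained, and
\begin{equation}\label{eq_Psi}
\Psi(L)\ge\log\err(e^L)-K/2,\qquad\Psi(0)\le(1+\rho)\log M.
\end{equation}

\underline{Step~1.} Let $(j,z,v)$ be a minimiser, and let $\pi\in\Pc([M])$ be the gradient of $\Lambda$ at $L-z\mathbf e_j-v$. Optimality in $v$ gives $v=K\pi$. If $z>0$, optimality in $z$ gives $\pi_j=\theta$. If $z=0$, then $(m,0,v)$ is a minimiser for every $m$, and so $\pi_m\le\theta$ for every $m$.

Let $S=\{m\colon\pi_m>\eta\}$ and $c=1-\pi(S)$. In both cases the hypothesis applies to $(\pi_m)_{m\in S}$. There are therefore letters $(x_m)_{m\in S}$ and $P\in\Pc(\Xc)$ such that
\[
f:=f_{s,P}^c\prod_{m\in S}W(\cdot|x_m)^{\pi_m}\quad\text{satisfies}\quad\int f\dy\le e^{-F}+\eta.
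\]
Set $\chi(m)=x_m$ for $m\in S$. Off $S$, define $\chi$ by Lemma~\ref{L_round}. The law $\tilde P$ of $\chi$ under $\pi(\cdot\,|\,S^{\complement})$ then satisfies $f_{s,\tilde P}^c\le e^{\varepsilon_\eta}f_{s,P}^c$. If $S=[M]$, take $\tilde P=P$.

\underline{Step~2.} After the output $y$ the log-likelihoods become $L^y=L+\log W(y|\chi)$. To bound $\Psi(L^y)$, keep $j$ and $z$, and add $\log W(y|x_m)-\log f_{s,\tilde P}(y)$ to $v_m$ for each $m\in S$. The term $\Lambda$ then increases by exactly $\log f_{s,\tilde P}(y)$. Since $v=K\pi$ and $|S|\le1/\eta$, the quadratic term increases by at most
\[
\sum_{m\in S}\pi_m\big(\log W(y|x_m)-\log f_{s,\tilde P}(y)\big)+\frac{\eta\,\omega(y)^2}{2}.
\]
Thus $e^{\Psi(L^y)-\Psi(L)}\le fe^{\varepsilon_\eta+\eta\omega^2/2}$. As $f\le\overline W$,
\[
\int e^{\Psi(L^y)-\Psi(L)}\dy\le e^{-F}+\eta+\int\overline W\big(e^{\varepsilon_\eta+\eta\omega^2/2}-1\big)\dy.
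\]
The last integral depends on neither $L$ nor $M$. It tends to zero with $\eta$, by \eqref{eq_integrable} and dominated convergence.

\underline{Step~3.} To obtain a measurable code, use at $L$ the control constructed for $L$ rounded down to $\eta\mathbb Z^M$. Since $\Psi$ is $1$-Lipschitz for the maximum norm, this costs a factor of at most $e^{2\eta}$. For small $\eta$, the resulting code therefore satisfies
\[
\int e^{\Psi(\log w_{hy})}\dy\le e^{-(F-\varepsilon)}e^{\Psi(\log w_h)}
\]
at every history. Iterating and using \eqref{eq_Psi} gives the claim with $C_\varepsilon=e^{K/2}$.
\end{proof}

\section{Applications}\label{S_app}

We give two settings in which the verification theorem is sharp.

\subsection{The Gaussian channel}\label{S_gauss}

Let $W(y|x)=\phi(y-x)$, where $\phi$ denotes the standard normal density in any dimension. Fix $A>0$. We admit the codes whose inputs satisfy $\sum_{t\le n}x_t^2\le nA$ for every message and every output sequence, and define $E_n(R)$ accordingly.

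For $0<R<\frac12\log(1+A)$ put $\beta=e^{2R}$. Let $\alpha$ be the positive root of
\[
\beta\alpha^2-(\beta-1)\alpha=\frac{\beta-1}{A},
\]
which lies in $(1-1/\beta,1)$, and set $\sigma^2=\alpha^2A/(\beta-1)$. In these parameters the sphere-packing exponent of \citet{shannon59} is
\[
\Esp(R)=\frac12\Big((1-\alpha)^2A+\sigma^2-1-\log\sigma^2\Big).
\]

\begin{theorem}\label{T_gauss}
For every $A>0$ and $0<R<\frac12\log(1+A)$, we have $\lim_nE_n(R)=\Esp(R)$.
\end{theorem}

Let $\gamma$, $U(\cdot|x)$ and $Q$ be the densities of the normal laws $\mathcal N(0,A)$, $\mathcal N(\alpha x,\sigma^2)$ and $\mathcal N(0,\beta\sigma^2)$. The input $\gamma$ to the channel $U$ produces the output $Q$. Put
\[
s=1-\beta(1-\alpha)\in(0,1),\qquad\rho=1/s-1,\qquad F=\Esp(R)+\rho R.
\]
We begin with the shell estimate of \citet{gallager65}, in the form we need.

\begin{lemma}\label{L_shell}
We have $0\le F\le A/2$. Moreover, for each $N\ge1$ there is a law $P_N$ on $\{x\in\R^N\colon|x|^2\le NA\}$ such that $\int f_{s,P_N}\dy\le e^{-NF+C\sqrt N}$, with $C$ independent of $N$.
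\end{lemma}

\begin{proof}
The definitions give $s\sigma^2=\alpha$ and $(1-s)/\beta=1-\alpha$. With $r=s(1-\alpha)/2>0$, we claim that
\[
\log U(y|x)-s\log\phi(y-x)-(1-s)\log Q(y)=r(x^2-A)+sF.
\]
Indeed, the coefficients of $y^2$ and $xy$ on the left vanish, and that of $x^2$ is $r$. The constant is found by averaging against $\gamma(x)U(y|x)$, which gives $s\Esp(R)+(1-s)R=sF$. Consequently
\begin{equation}\label{eq_gauss}
\int\gamma(x)e^{r(x^2-A)}\phi(y-x)^s\,\mathrm dx=\big(e^{-F}Q(y)\big)^s.
\end{equation}
By Jensen's inequality the left side is at least $(e^{-A/2}\phi(y))^s$. Taking $s$-th roots and integrating gives $F\le A/2$. Clearly $F\ge0$.

Let $P_N$ be $\gamma^{\otimes N}$ conditioned on $NA-\sqrt N\le|x|^2\le NA$. By the central limit theorem, the probability of this event is bounded below uniformly in $N$. Hence $P_N$ has density at most $e^{C\sqrt N}e^{r(|x|^2-NA)}\gamma^{\otimes N}(x)$, and \eqref{eq_gauss} gives the estimate.
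\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_gauss}]
\underline{Step~1.} Regard $N+2$ channel uses as one, with input set $\{x\in\R^{N+2}\colon|x|^2\le NA\}$. Every code for this channel is admissible, and \eqref{eq_integrable} holds because $\omega$ grows linearly. We bound $\Hc_s(\pi)$ when all $\pi_i\le\frac12$. Put
\[
c=1-\sum_i\pi_i,\qquad b=\max\Big\{0,\ 2\max_i\pi_i-\sum_i\pi_i\Big\}\le c,
\]
with $b=0$ for the empty family. Let $\kappa=b/c\in[0,1]$, or $\kappa=0$ if $c=0$. There are unit vectors $u_i\in\R^2$ with $\sum_i\pi_iu_i=(b,0)$. If $b=0$ this is because the weights are the side lengths of a closed polygon. Otherwise we point the largest weight in one direction and all the others in the opposite one.

Give atom $i$ the input $(\sqrt{NA}\,u_i,0,\dots,0)$. For the cloud, let $N'=\lfloor(1-\kappa^2)N\rfloor$ and use the random input
\[
\big(-\kappa\sqrt{NA},\,0,\,X,\,0,\dots,0\big),\qquad X\sim P_{N'},
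\]
where $X$ is absent if $N'=0$. Its energy is at most $NA$. The integrand in $\Hc_s(\pi)$ now factorises. In the first two coordinates the terms linear in $y$ cancel, so these coordinates contribute $\exp(-(1-c+c\kappa^2)NA/2)$ to the integral. By H\"older's inequality the next $N'$ coordinates contribute
\[
\int\phi^{1-c}f_{s,P_{N'}}^c\dy\le\Big(\int f_{s,P_{N'}}\dy\Big)^c,
\]
and the remaining ones contribute $1$. By Lemma~\ref{L_shell},
\[
\Hc_s(\pi)\le-(1-c+c\kappa^2)\frac{NA}{2}-c(1-\kappa^2)NF+C\sqrt N\le-NF+C\sqrt N.
\]
Theorem~\ref{T_ver} with $\theta=\frac12$ gives $\liminf_nE_n(R)\ge(NF-C\sqrt N)/(N+2)-\rho R$. As $N\to\infty$ the right side tends to $\Esp(R)$.

\underline{Step~2.} The reverse inequality is the classical change of measure \citep{pinsker68,haroutunian77}, which we include for completeness. Fix $R'\in(0,R)$ and let $\alpha,\beta,\sigma,U,Q$ now correspond to $R'$. Run an admissible code of rate $R$, with its decoder, on the channel $U$. Given the message and the past, $\log\big(U(Y_t|x_t)/Q(Y_t)\big)$ has mean $R'+\alpha^2(x_t^2-A)/(2\beta\sigma^2)$ and variance at most $C(1+x_t^2)$. By the energy constraint and Chebyshev's inequality, the sum of these variables exceeds $n(R+R')/2$ with probability $O(1/n)$. The probability that it does not, and that the decoder is correct, is at most $e^{n(R+R')/2}/M$. So the error probability on $U$ is $1-o(1)$, uniformly over codes.

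The relative entropy of the law of $(\Theta,Y_1,\dots,Y_n)$ on $U$, with respect to its law on $W$, is at most $n\Esp(R')$. If $p$ is the error probability on $W$, the data processing inequality gives
\[
(1-o(1))\log(1/p)-\log2\le n\Esp(R').
\]
Let $n\to\infty$ and then $R'\uparrow R$.
\end{proof}

\subsection{The zero-rate exponent}

We return to finite channels with positive entries, and use Definition~\ref{D_ham} with atoms only. Put
\[
\mu(\theta)=-\Hc(\theta,1-\theta),\qquad\nu(\theta)=\inf\big\{-\Hc(\pi)\colon\max_i\pi_i\le\theta\big\},
\]
where $\pi$ ranges over probability vectors of any finite length. The function $\mu$ is continuous and non-negative, symmetric about $\frac12$, and zero at $0$. Let $\theta_*$ be its smallest maximiser.

\begin{theorem}\label{T_zero}
Let $F_0=\sup_{0<\theta\le1/2}\min\{\mu(\theta),\nu(\theta)\}$. Then $\lim_{R\downarrow0}E(R)\ge F_0$, with equality if $\mu$ is concave on $[0,\theta_*]$.
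\end{theorem}

\begin{proof}
\underline{Step~1.} We check the hypothesis of Theorem~\ref{T_ver}. If one weight equals $\theta$, give a common letter to the cloud and to all the other atoms. This shows $\Hc_s(\pi)\le-\mu(\theta)$. If all weights are at most $\theta$, split $c$ into further weights at most $\theta$, and choose optimal letters for the enlarged vector. Let $P$ be the weighted distribution of the letters given to the new weights. Hoeffding's lemma gives $\log f_{s,P}(y)\le P(\log W(y|\cdot))+sB^2/8$, so $\Hc_s(\pi)\le-\nu(\theta)+sB^2/8$. Therefore
\[
E(R)\ge\min\{\mu(\theta),\nu(\theta)\}-sB^2/8-\rho R.
\]
Let $R\downarrow0$ and then $s\downarrow0$.

\underline{Step~2.} Assume concavity and let $F>F_0$. We claim that there are $\theta\in(0,\frac12]$, $g\ge0$, $M\ge2$ and $\pi\in\Pc([M])$ with
\begin{equation}\label{eq_tangent}
\max_i\pi_i\le\theta,\qquad\Hc(\pi)\ge-F,\qquad\mu(u)\le F+g(u-\theta)\quad\text{for }u\in[0,1].
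\end{equation}
If $F\ge\mu(\theta_*)$, take $\theta=\frac12$, $g=0$ and $\pi=(\frac12,\frac12)$. Otherwise take $\theta\in(0,\theta_*)$ with $\mu(\theta)=F$, and let $g$ be a supergradient there of $\mu|_{[0,\theta_*]}$. Since $F>F_0$ we have $\nu(\theta)<F$, which provides $\pi$.

Fix any $(n,M)$-code. At a history $h$, write $L=\log w_h$ and $r=n-|h|$. For two distinct messages $i,j$ put
\begin{gather*}
z_1=L_i-(1-\theta)gr,\qquad z_2=L_j+\theta gr,\\
T(h)=-\sqrt n\log\big(e^{-z_1/\sqrt n}+e^{-z_2/\sqrt n}\big)-rF.
\end{gather*}
Let $u=\partial T/\partial z_1\in[0,1]$. By Hoeffding's lemma, with $C$ independent of $n$,
\[
T(hy)-T(h)\ge u\log W(y|\chi_h(i))+(1-u)\log W(y|\chi_h(j))+g(u-\theta)+F-C/\sqrt n.
\]
So \eqref{eq_tangent} gives $\sum_ye^{T(hy)}\ge e^{T(h)-C/\sqrt n}$. When $r=0$ we have $e^{T(h)}\le\err(w_h)$. By backward induction,
\begin{equation}\label{eq_two}
\log V(h)\ge\min\{z_1,z_2\}-rF-C\sqrt n.
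\end{equation}

\underline{Step~3.} Stop at the first history at which the two largest log-likelihoods differ by at least $gr$. This happens at the latest when $r=0$, and the overshoot is at most $B+g$. At such a history, take for $i$ and $j$ the two most likely messages, in that order. Then $0\le z_1-z_2\le B+g$, and since $\pi_i\le\theta$,
\[
\min\{z_1,z_2\}+B+g\ge\theta z_1+(1-\theta)z_2=\theta L_i+(1-\theta)L_j\ge\pi(L).
\]
By \eqref{eq_sub} and \eqref{eq_tangent}, the sum of $e^{\pi(L)-rF}$ over the stopped histories is at least $e^{-nF}$. Summing \eqref{eq_two} over them, in exponential form, gives $V(\emptyset)\ge e^{-nF-C\sqrt n}$. As $p(n,M)$ is non-decreasing in $M$, it follows that $E(R)\le F$ for all $R>0$.
\end{proof}

\begin{example}
Let $\Xc=\Yc=\{0,1\}$, and consider the concave function
\[
\mu_0(\theta)=-\log\sum_yW(y|0)^\theta W(y|1)^{1-\theta}.
\]
The difference $e^{-\mu_0(\theta)}-e^{-\mu_0(1-\theta)}$ is a linear combination of at most four exponentials. It therefore vanishes either identically or only at $0$, $\frac12$ and $1$. After exchanging the inputs if necessary, $\mu=\mu_0$ on $[0,\frac12]$, so equality holds in Theorem~\ref{T_zero}. We claim that
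\begin{equation}\label{eq_binary}
\lim_{R\downarrow0}E(R)=\max_{l\ge2}\ \min\Big\{\mu_0\Big(\frac1l\Big),\ \mu_0\Big(\frac2{l+1}\Big)\Big\}.
\end{equation}
Here $-\Hc(\pi)$ is the largest value of $\mu_0$ at a subset sum of $\pi$.

If all weights are at most $1/l$, some subset sum lies in $[1/l,2/(l+1)]$. This is clear if a weight equals $1/l$. Otherwise, merge pairs of weights for as long as some pair has sum below $1/l$. At least $l+1$ weights remain, and the two smallest have the required sum. Taking $\theta=1/l$ proves ``$\ge$'' in \eqref{eq_binary}.

Conversely, suppose $0<F\le\min\{\mu(\theta),\nu(\theta)\}$. Write $\{\mu_0\ge F\}=[\theta_1,\theta_2]$ and $l=\lfloor1/\theta_1\rfloor$. Then $l\ge2$ and $1/(l+1)<\theta_1\le\theta$. The uniform vector of length $l+1$ therefore has a subset sum in $[\theta_1,\theta_2]$, which forces $\theta_2\ge2/(l+1)$. So $[\theta_1,\theta_2]$ contains both $1/l$ and $2/(l+1)$, which proves ``$\le$''.

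For a symmetric channel \eqref{eq_binary} reduces to $\mu_0(1/3)$, the value found by \citet{berlekamp64}.
\end{example}

\appendix

\section{Rounding an input distribution}\label{S_round}

We work in the setting of Section~\ref{S_ver}, with $s>0$ fixed.

\begin{lemma}\label{L_round}
There are measurable functions $\varepsilon_\eta$ on $\Yc$, $\eta\in(0,1)$, with $0\le\varepsilon_\eta\le\omega$ and $\varepsilon_\eta\to0$ pointwise as $\eta\downarrow0$, which have the following property. Given $P\in\Pc(\Xc)$ and finitely many weights $\pi_m\in(0,\eta]$ with sum $c\in(0,1]$, there are letters $x_m$ such that $\tilde P=c^{-1}\sum_m\pi_m\delta_{x_m}$ satisfies $f_{s,\tilde P}^c\le e^{\varepsilon_\eta}f_{s,P}^c$.
\end{lemma}

\begin{proof}
By compactness, $\Xc$ can be partitioned into at most $\eta^{-1/2}$ Borel cells of diameter at most $\delta_\eta$, where $\delta_\eta\to0$. Pick a point in each cell. Divide $[0,c)$ into consecutive intervals in two ways: once with lengths $\pi_m$, and once with lengths $cP(O)$, where $O$ runs over the cells. Let $x_m$ be the point picked in the cell whose interval contains the left endpoint of the $m$-th interval.

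Each cell $O$ receives a total weight within $\eta$ of $cP(O)$. Let $o_\eta(y)$ be the modulus of continuity of $W(y|\cdot)^s$ at distance $\delta_\eta$. Using $\log u\le u-1$, we get
\[
c\log\frac{f_{s,\tilde P}(y)}{f_{s,P}(y)}
\le\frac{(c\tilde P-cP)\big(W(y|\cdot)^s\big)}{s\,P\big(W(y|\cdot)^s\big)}
\le\frac{\sqrt\eta\,\overline W(y)^s+o_\eta(y)}{s\min_xW(y|x)^s}.
\]
The left side is also at most $\omega(y)$. Take $\varepsilon_\eta$ to be the smaller of the two bounds.
\end{proof}

\end{document}
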